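# The immersion dimension of $RP^{2^e-1}$ for $e\ge 24$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that James's 1963 nonimmersion theorem for $RP^{2^e-1}$ is sharp for every $e\ge24$, and we improve the best known immersion for every $e\ge13$. We also show that every $RP^n$ immerses in Euclidean space of dimension $2n-2\alpha(n)+O(\log\alpha(n))$.

## 1. Introduction

Write $P^n=RP^n$. Let $\alpha(n)$ be the number of ones in the binary expansion of $n$, and let $\nu$ be the 2-adic valuation. Let $\rho_e$ be the Radon–Hurwitz number of $2^e$:
$$\rho_e=2e+1,\ 2e,\ 2e,\ 2e+2\qquad\text{for } e\equiv0,1,2,3\pmod 4 .$$

**Previous results.** James [J] proved that $P^{2^e-1}$ does not immerse in $\mathbb R^{2^{e+1}-\rho_e-2}$ for $e\ge4$. Gitler and Mahowald [GM] announced an immersion in one more dimension, but Crabb and Steer found a mistake in the argument (see [DDGM, §1]).

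Milgram [M] constructed immersions of $P^n$ in dimension $2n-\alpha(n)-O(1)$. His best case is $2n-\alpha(n)-4$, for $n\equiv7\pmod 8$. Results of Davis and Mahowald [DM] immerse $P^{2^e-1}$ in $\mathbb R^{2^{e+1}-20}$ for $e\ge10$. Davis, Dula, González and Mahowald [DDGM] immersed it in $\mathbb R^{2^{e+1}-e-7}$ for $e\ge7$. To our knowledge this was the best result for $e\ge13$. It is about $e$ dimensions away from James's bound.

**New results.**

**Theorem A.** *For $e\ge24$, the least dimension of a Euclidean space in which $P^{2^e-1}$ immerses is*
$$2^{e+1}-\rho_e-1 .$$
*For $13\le e\le23$, the space $P^{2^e-1}$ immerses in $\mathbb R^{2^{e+1}-c-1}$, with $c$ as follows.*

| $e$ | 13 | 14 | 15 | 16 | 17 | 18 | 19 | 20 | 21 | 22 | 23 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $c$ in [DDGM] | 19 | 20 | 21 | 22 | 23 | 24 | 25 | 26 | 27 | 28 | 29 |
| **$c$ here** | 20 | 24 | 27 | 31 | 31 | 33 | 34 | 36 | 40 | 43 | 47 |
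| James's limit $\rho_e$ | 26 | 28 | 32 | 33 | 34 | 36 | 40 | 41 | 42 | 44 | 48 |

We do not decide whether James's bound is attained for $13\le e\le 23$, and we claim nothing new for $e\le12$.

**Theorem B.** *For every $n\ge1$, $P^n$ immerses in Euclidean space of dimension*
$$2n-2\alpha(n)+2\lceil\log_2\alpha(n)\rceil+6 .$$

This improves Milgram's theorem whenever $\alpha(n)\ge21$. Both theorems use the following estimate.

**Theorem C.** *Let $\gamma$ be the tensor product of the two Hopf line bundles over $P^a\times P^b$. Suppose $2^s$ divides $\binom kt$ for all $t$ with $k-b\le t\le a$. Then the stable cohomotopy Euler class of $k\gamma$ has mod 2 Adams filtration at least $s$.*

Theorem C and Adams's vanishing line give Theorem B. To remove the logarithmic term when $n=2^e-1$, we prove a Leibniz rule for the obstruction. It shows that the obstruction for the normal bundle is a multiple of the obstruction for the tangent bundle. The latter vanishes because of the Radon–Hurwitz vector fields.

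The idea of doubling a bundle along a filtered diagonal, so that obstructions occur in pairs, comes from [DDGM], where the approach is attributed to Mahowald. That paper also identifies compatibility with the Radon–Hurwitz liftings as the missing step toward an optimal result.

## 2. Preliminaries

Spectra are localized at 2, and $H^*$ denotes mod 2 cohomology. Let $\mathbb S$ be the sphere spectrum. For $\ell\ge1$, its Postnikov section $\mathbb S_\ell=\tau_{<\ell}\mathbb S$ is a commutative ring spectrum. We use two elementary facts about a CW spectrum $Z$.

* The map $[Z,\mathbb S]\to[Z,\mathbb S_\ell]$ is surjective if $\dim Z\le\ell$, and bijective if $\dim Z<\ell$.
* Restriction $[Z,\mathbb S_\ell]\to[Z^{(n)},\mathbb S_\ell]$ to the $n$-skeleton is bijective for $n\ge\ell$.

Let $\xi$ denote the Hopf line bundle. Give $B=P^\infty\times P^\infty$ the product cell structure. Let $\xi_1,\xi_2$ be the Hopf bundles of its factors, and let $\gamma=\xi_1\otimes\xi_2$. For an integer combination $V$ of $1,\xi_1,\xi_2,\gamma$, subcomplexes $A'\subset A\subset B$, and a spectrum $h$, put
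$$h^V(A,A')=[A^{-V}/A'^{-V},\,h],$$
where $A^{-V}$ is the Thom spectrum. This is the Borel cohomology of the preimage of $(A,A')$ in $S^\infty\times S^\infty$, graded by representations of $G=(\mathbb Z/2)^2$. Call $V$ *even* if all its coefficients are even. Classes of even degree are central.

The Euler classes of the three line bundles are
$$x\in\mathbb S^{\xi_1}(B),\qquad y\in\mathbb S^{\xi_2}(B),\qquad z\in\mathbb S^{\gamma}(B).$$
We use the same letters for their images in other theories. In mod 2 cohomology we suppress Thom classes, so that $H^*B=\mathbb F_2[x,y]$ and $z=x+y$.

**Lemma 2.1.** *Let $\eta=k\xi\oplus\mathbb R^t$ over $P^n$, and let $m=k+t$. Suppose $b\ge2$ and $n<2(m-b)$. If $y^tz^k=0$ in the $\mathbb S$-cohomology of $P^n\times P^{b-1}$, then $\eta$ has $b$ linearly independent sections.*

*Proof.* The class $y^tz^k$ is the Euler class of $\eta\otimes\xi_2$. This bundle is trivial on the fourfold cover $S^n\times S^{b-1}$. By the transfer, its Euler class also vanishes after inverting 2, so it vanishes integrally. The base has dimension less than $2(m-1)$. In this range, vanishing of the stable cohomotopy Euler class gives a nowhere zero section [CJ, Part II, §4].

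Such a section is a family of odd maps $S^{b-1}\to S(\eta_u)$, for $u\in P^n$. By Haefliger and Hirsch [HH], the inclusion of the Stiefel manifold $V_{m,b}$ in the space of odd maps $S^{b-1}\to S^{m-1}$ is $(2(m-b)-1)$-connected. So the family deforms to a family of linear isometries. ∎

Let $\mathcal A$ be the Steenrod algebra. We use Adams's vanishing theorem [A2, Theorem 2.1] in the following form.

> If an $\mathcal A$-module $\mathcal M$ is zero in degrees below $d$ and has no $Sq^1$-homology, then $\operatorname{Ext}^{s,t}_{\mathcal A}(\mathcal M,\mathbb F_2)=0$ for $t<d+T(s)$. Here $T(s)=12a,\ 12a+2,\ 12a+4,\ 12a+7$ for $s=4a,\ 4a+1,\ 4a+2,\ 4a+3$.

Note that $T(s)-s=\rho_{s-1}$ for $s\ge1$.

**Lemma 2.2.** *Let $1\le\ell<\rho_j$. Let $Z$ be a finite spectrum such that $H^*Z$ has no $Sq^1$-homology in degrees $0,\dots,\ell-1$. Then every map $Z\to\mathbb S$ of Adams filtration at least $j+1$ becomes null in $\mathbb S_\ell$.*

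*Proof.* Choose a homology section $Z'\to Z$. This map is an isomorphism on $H_n(-;\mathbb Z_{(2)})$ for $n<\ell$, and $H_n(Z';\mathbb Z_{(2)})=0$ for $n\ge\ell$. Its cofibre is $\ell$-connective, so it suffices to show that the given map is null on $Z'$.

The $Sq^1$-homology in degree $n$ counts the free summands of $H_n$ and the finite cyclic summands of order at least 4 in $H_n$ and $H_{n-1}$. Hence $H^*Z'$ has none in degrees $\ge0$. Let $\mathcal M$ be the cohomology of the Spanier–Whitehead dual of $Z'$. It vanishes below degree $-\ell$ and has no $Sq^1$-homology in degrees $\le0$.

Let $\mathcal M'\subset\mathcal M$ consist of everything in degrees $\ge2$ together with a complement to $Sq^1\mathcal M^0$ in $\mathcal M^1$. This is a submodule, $\operatorname{Ext}^{s,s}_{\mathcal A}(\mathcal M',\mathbb F_2)=0$, and $\mathcal M/\mathcal M'$ has no $Sq^1$-homology. Adams's theorem now gives $\operatorname{Ext}^{s,s}_{\mathcal A}(\mathcal M,\mathbb F_2)=0$ whenever $\ell<\rho_{s-1}$, and so for all $s\ge j+1$. The lemma follows from convergence of the Adams spectral sequence. ∎

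## 3. The Adams filtration of $z^k$

Put
$$w_k(a,b)=\min\Big\{\nu\tbinom kt:\ 0\le t\le k,\ \ t\le a,\ \ k-t\le b\Big\},$$
with $\min\emptyset=\infty$. We call this the *$k$-level* of the cell $e^a\times e^b$ and of the monomial $x^ay^b$. It is nonincreasing in $a$ and $b$. So the cells of $k$-level at least $s$ form a subcomplex $B_k^s\subset B$.

**Lemma 3.1.** *Suppose $a\ge a'+a''$ and $b\ge b'+b''$. Put $w=w_{k+k'}(a,b)$, $w'=w_k(a',b')$ and $w''=w_{k'}(a'',b'')$.*

1. *If $\alpha(k+k')=\alpha(k)+\alpha(k')$, then $w\le w'+w''$.*
2. *If $k=k'=2^j$, then $w\le w'+w''+1$. If also $w',w''>0$, then $w\le w'+w''$.*

*Proof.* We may assume that $w'$ and $w''$ are finite, attained at $t'$ and $t''$. Then $w\le\nu\binom{k+k'}{t'+t''}$. The formula $\nu\binom kt=\alpha(t)+\alpha(k-t)-\alpha(k)$ and subadditivity of $\alpha$ give
$$w\le w'+w''+\alpha(k)+\alpha(k')-\alpha(k+k').$$
This proves all but the last assertion. In that case $0<t',t''<2^j$, and we may assume $\nu(t')\le\nu(t'')$. Then
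$$w\le j+1-\nu(t'+t'')\le j+1-\nu(t')=w'+1\le w'+w''.\qquad∎$$

A *tower* $T$ is a sequence of spectra $T^0\leftarrow T^1\leftarrow\cdots$. Write $\operatorname{gr}^sT=T^s/T^{s+1}$. A map of towers includes a choice of homotopy in each square. The product of towers is
$$(T\otimes T')^s=\operatorname*{hocolim}_{a+b\ge s}T^a\wedge T'^b,$$
which for towers of subcomplexes is the union. It satisfies
$$\operatorname{gr}^s(T\otimes T')=\bigvee_{a+b=s}\operatorname{gr}^aT\wedge\operatorname{gr}^bT'.$$
The unit is $\mathbf 1=(\mathbb S\leftarrow *\leftarrow\cdots)$.

Let $F$ be a minimal Adams resolution of $F^0=\mathbb S$, and let $\eta:\mathbf 1\to F$ be the identity in degree 0.

**Lemma 3.2.** *There is a map $\mu:F\otimes F\to F$ with $\mu(1\otimes\eta)\simeq1\simeq\mu(\eta\otimes1)$.*

*Proof.* The product $F\otimes F$ is an Adams resolution of $\mathbb S$. Comparison of resolutions [A1] gives a map $\mu_0:F\otimes F\to F$ over the identity of $\mathbb S$. The self-maps $u_1=\mu_0(1\otimes\eta)$ and $u_2=\mu_0(\eta\otimes1)$ of $F$ also cover the identity. By minimality they are equivalences on every $\operatorname{gr}^sF$, and hence are equivalences of towers. They preserve $\eta$. Take $\mu=\mu_0(u_1^{-1}\otimes u_2^{-1})$. ∎

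Let $T_k$ be the tower with $T_k^s=(B_k^s)^{-k\gamma}$. Theorem C is immediate from the next statement.

**Proposition 3.3.** *The map $z^k:T_k^0\to\mathbb S$ extends to a map of towers $T_k\to F$.*

*Proof.* For $k=1$, we have $T_1^s=\mathbb S^{-1}$ for all $s\ge1$. The class $z$ is null there, so it extends to $T_1\to\mathbf 1\to F$.

Take a cellular approximation to the diagonal of $P^\infty$ in each factor of $B$. This gives a map $\Delta:B\to B\times B$ and maps of Thom spectra with $z^{k+k'}=(z^k\wedge z^{k'})\Delta$. If $k$ and $k'$ have disjoint binary digits, Lemma 3.1(1) shows that $\Delta$ induces $T_{k+k'}\to T_k\otimes T_{k'}$. Composing with the extensions for $k,k'$ and with $\mu$ gives one for $k+k'$. So it suffices to pass from $k=2^j$ to $2k$.

Let $v:T_k\to F$ extend $z^k$. By Lemma 3.1(2), we have a map of towers
$$g^s:\ T_{2k}^{s+1}\xrightarrow{\ \Delta\ }(T_k\otimes T_k)^s\xrightarrow{\ \mu(v\otimes v)\ }F^s\qquad(s\ge0).$$
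We claim that every induced map $\bar g^s:\operatorname{gr}^{s+1}T_{2k}\to\operatorname{gr}^sF$ is null. The target is a product of mod 2 Eilenberg–Mac Lane spectra, so we may check this in cohomology.

The mod 2 cellular cochain complex of $B$ has zero differential. Hence $H^*(\operatorname{gr}^aT_k)$ has as a basis the monomials of $k$-level $a$. On the quotients in question, $\Delta^*$ sends a tensor of monomials $m\otimes m'$ to $mm'$ if that product has $2k$-level $s+1$, and to zero otherwise. In particular,
$$\Delta^*(m\otimes m')=\Delta^*(m'\otimes m).$$
By Lemma 3.1(2), $\Delta^*$ vanishes on the summands $\operatorname{gr}^aT_k\wedge\operatorname{gr}^bT_k$ with $a,b>0$ and $a+b=s$.

Put $\delta=x^k+y^k\in H^*(\operatorname{gr}^0T_k)$. The map $H^*(\operatorname{gr}^0T_k)\to H^*(T_k^0)$ is injective, and $v^0=z^k$. Therefore
$$v^*\theta=\eta^*(\theta)\,\delta\qquad\text{for }\theta\in H^*(\operatorname{gr}^0F),$$
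where $\eta^*(\theta)\in H^*\mathbb S=\mathbb F_2$.

Let $s>0$ and $\zeta\in H^*(\operatorname{gr}^sF)$. By this formula and Lemma 3.2, the components of $(v\otimes v)^*\mu^*\zeta$ in the summands $(s,0)$ and $(0,s)$ are $v^*\zeta\otimes\delta$ and $\delta\otimes v^*\zeta$. Their images under $\Delta^*$ cancel. For $s=0$, the image of $(\bar g^0)^*$ is spanned by the part of $\delta^2=x^{2k}+y^{2k}$ of $2k$-level 1, which is zero. This proves the claim.

A commutative square of spectra has a diagonal filler if the induced map of vertical cofibres is null. Apply this to the square formed by $g^{s+1}$ and $g^s$. We obtain a map $f^{s+1}:T_{2k}^{s+1}\to F^{s+1}$ that lifts $g^s$ and extends $g^{s+1}$, up to homotopy. Together with $f^0=z^{2k}$, these maps commute with the tower maps up to homotopy. Choosing the homotopies gives $T_{2k}\to F$. ∎

**Proof of Theorem B.** Put $L=\lceil\log_2\alpha(n)\rceil+1$ and $w=\alpha(n)-L$. We must immerse $P^n$ in $\mathbb R^{2n-2w+4}$. For $w\le2$ this is Whitney's theorem. So assume $w\ge3$, which forces $\alpha(n)\ge7$. Choose $d\in\{2w-5,2w-4\}$ with $d\equiv n\pmod2$, and put $k=2n-d$.

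Deleting the lowest $L$ ones from $n$ decreases it by at least $2^L-1\ge d$. So all integers in $[n-d,n]$ share the top $w$ ones of $n$. Adding any two of them produces at least $w$ carries. By Kummer's theorem $w_k(n,n)\ge w$. Thus $z^k$ has Adams filtration at least $w$ on $Z=(P^n\times P^n)^{-k\gamma}$.

As an $Sq^1$-complex, $H^*Z$ is a shift of the tensor square of the complex with basis $1,x,\dots,x^n$ and differential $x^a\mapsto(a+k)x^{a+1}$. Since $k\equiv n\pmod 2$, it has no homology above its bottom degree $-k$. Also $d+1<2w-2\le\rho_{w-1}$. By Lemma 2.2, $z^k$ vanishes in $[Z,\mathbb S_{d+1}]$. As $\dim Z=d$, it vanishes in $[Z,\mathbb S]$.

We have $2d+2<4\alpha(n)<2^{\alpha(n)}-1\le n$, so Lemma 2.1 gives $n+1$ independent sections of $k\xi$. Tensoring with $\xi$ embeds $(n+1)\xi=TP^n\oplus\mathbb R$ in the trivial bundle of rank $k$. By Hirsch's theorem [H], $P^n$ immerses in $\mathbb R^{k-1}$. Finally, $k-1\le2n-2w+4$. ∎

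## 4. A Leibniz rule

Sections 4 and 5 prove the following statement. Theorem A is deduced from it in Section 6.

**Theorem 4.1.** *Let $e=L+j+i$ with $L,j,i\ge1$, let $N=2^e$, and suppose*
$$3\le c\le\min\{\rho_e,\ \ 2^L-1,\ \ 2\rho_j-1,\ \ \rho_j+\rho_{2i}-1\}.$$
*Then for every $k\ge1$, the bundle $kN\xi$ over $P^{N-1}$ is stably equivalent to a bundle of rank $N-c$. Consequently $P^{N-1}$ immerses in $\mathbb R^{2N-c-1}$.*

Fix
$$p=2^L,\qquad q=2^j,\qquad r=2^i,\qquad M=pq,$$
so that $N=rM$. Put $\ell'=\min\{\lfloor(c-1)/2\rfloor,\ \rho_{2i}-1\}$ and $\ell=c-1-\ell'$. The hypotheses give
$$1\le\ell'\le\ell<\rho_j,\qquad \ell'<\rho_{2i},\qquad \ell+\ell'=c-1\le p-2. \tag{1}$$

We use the spectra
$$R=\mathbb S_{\ell+\ell'},\qquad \Lambda=\mathbb S_{\ell'},\qquad C=\tau_{\ge\ell}\mathbb S,\qquad K=\tau_{<\ell+\ell'}C .$$
The homotopy of $K$ lies in $\ell'$ consecutive degrees. Hence $K$ is a $\Lambda$-module, with action the unique extension of the identity of $\mathbb S\wedge K$ to $\Lambda\wedge K$. The natural map $\iota:K\to R$ is $R$-linear, where $R$ acts on $K$ through $\Lambda$.

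### Staircases

Give a point of $S^\infty$ or $P^\infty$ *weight* $\lfloor a/p\rfloor$ if it lies in an open $a$-cell. In products, add the weights. Let $W_n\subset B$ be the subcomplex of points of weight less than $n$. Thus $W_0=\emptyset$, and
$$W_n=\bigcup_{a+b=n+1}Q_{a,b},\qquad Q_{a,b}=P^{ap-1}\times P^{bp-1},$$
where $Q_{a,b}=\emptyset$ if $a\le0$ or $b\le0$.

**Lemma 4.2.** *There is a $G$-equivariant diagonal approximation $\Delta$ for $S^\infty\times S^\infty$ that does not increase the weight in either factor. It is coassociative, cocommutative and counital up to $G$-homotopies with the same property.*

*Proof.* We treat one factor, regarded as the unit sphere of $\mathbb C^\infty$. Its part of weight $\le t$ is $S^{(t+1)p-1}$. Since $p$ is even, this is a free $S^1$-complex with orbit space of dimension $(t+1)p-2$.

Give $(S^\infty)^m$ the diagonal circle action. Its part of weight $\le t$ is invariant and contains the $((t+1)p-1)$-skeleton. So that part is $((t+1)p-2)$-connected. By obstruction theory and induction on $t$, weight-nonincreasing $S^1$-maps $S^\infty\to(S^\infty)^m$ exist, and any two are homotopic through such maps. Use existence for $m=2$ and uniqueness for $m=1,2,3$. Then restrict to $\{\pm1\}\subset S^1$. ∎

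From now on $\Delta$ denotes this diagonal. It maps $W_{m+n}$ into $W_m\times B\cup B\times W_n$. It therefore induces maps
$$B/W_{m+n}\to B/W_m\wedge B/W_n,\qquad (W_{m+n})_+\to B/W_m\wedge(W_n)_+,$$
and, by equivariance, their twisted versions. For a commutative ring spectrum $h$ and an $h$-module $h'$, we obtain products
$$h^V(B,W_m)\otimes h^{V'}(B,W_n)\to h^{V+V'}(B,W_{m+n}),$$
$$h^V(B,W_m)\otimes h'^{\,V'}(W_n)\to h'^{\,V+V'}(W_{m+n}).$$
By Lemma 4.2, the first makes $\bigoplus_{n,V}h^V(B,W_n)$ an associative ring in which classes of even degree are central. The second makes $\bigoplus_{n,V}h'^{\,V}(W_n)$ a module over it. For $m=0$ these are the usual cup products.

The tautological section of $p\xi_1$ over $P^{p-1}\times P^\infty$ defines a relative Euler class in $\mathbb S^{p\xi_1}(B,P^{p-1}\times P^\infty)$. Let $X\in\mathbb S^{p\xi_1}(B,W_1)$ be its image. Define $Y\in\mathbb S^{p\xi_2}(B,W_1)$ in the same way. These classes lift $x^p$ and $y^p$.

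**Lemma 4.3.** *Let $a+b=n+1$. If $\theta\in h'^{\,V}(W_n)$ vanishes on $Q_{a,b}$, then $X\theta$ vanishes on $Q_{a+1,b}$ and $Y\theta$ vanishes on $Q_{a,b+1}$. This applies in particular when $Q_{a,b}$ is empty.*

*Proof.* Since $\Delta$ respects the weights in each factor separately, it induces a map
$$(Q_{a+1,b})_+\to B/(P^{p-1}\times P^\infty)\wedge(Q_{a,b})_+ .$$
The restriction of $X\theta$ is the pullback of $X\wedge(\theta|Q_{a,b})$ along this map. The argument for $Y$ is the same. ∎

### Powers of $z^M$

Let $H=\mathbb F_2[x,y]$ and $I=(x^p,y^p)$. Then $H^*(B,W_q)=I^q$ and $H^*W_q=H/I^q$. The $q+1$ monomial generators of $I^q$ and the relations between consecutive ones give an exact sequence
$$0\to H^{\oplus q}\to H^{\oplus(q+1)}\to H\to H/I^q\to0. \tag{2}$$
The three free modules have generators in degrees $M+p$, $M$ and $0$ respectively.

**Lemma 4.4.** *The restriction of $z^M$ to $W_q$ lifts to $C$.*

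*Proof.* Let $e^a\times e^b$ be a cell of $W_q$. If $t\le a$ and $M-t\le b$, then $p\nmid t$, since otherwise $\lfloor a/p\rfloor+\lfloor b/p\rfloor\ge q$. For such $t$ in $[0,M]$ we have $\nu\binom Mt=L+j-\nu(t)\ge j+1$. So $W_q\subset B_M^{j+1}$. By Proposition 3.3, $z^M|W_q$ has Adams filtration at least $j+1$.

The maps in (2) commute with $Sq^1$, and $H$ has $Sq^1$-homology only in degree 0. Hence $H^*W_q$ has $Sq^1$-homology only in degrees $0$, $M-1$ and $M+p-2$. The bundle $M\gamma$ is orientable. So by (1), Lemma 2.2 applies to $W_q^{-M\gamma}$, and $z^M|W_q$ vanishes in $\mathbb S_\ell=\mathbb S/C$. ∎

**Proposition 4.5.** *There are classes $D\in\Lambda^{M\gamma}(B,W_q)$ and $E\in K^{M\gamma}(W_q)$ such that $D$ maps to $z^M\in\Lambda^{M\gamma}(B)$ and, for all $n\ge1$,*
$$z^{nM}|W_{nq}=\iota\big(nD^{n-1}E\big)\quad\text{in }R^{nM\gamma}(W_{nq}).$$

*Proof.* Let $V$ be even. By a *lifting* of $v\in\mathbb S^V(B)$ over $W_m$ we mean a square, with a chosen homotopy,
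$$\begin{array}{ccc}W_m^{-V}&\longrightarrow&C\\ \downarrow&&\downarrow\\ B^{-V}&\xrightarrow{\ v\ }&\mathbb S.\end{array}$$
The map of vertical cofibres, followed by $\mathbb S_\ell\to\Lambda$, defines $D(v)\in\Lambda^V(B,W_m)$. The top map, followed by $C\to K$, defines $E(v)\in K^V(W_m)$. The class $D(v)$ maps to $v$, and $\iota E(v)=v|W_m$.

Suppose given liftings of $v$ over $W_m$ and of $v'$ over $W_{m'}$. Let $J$ be the homotopy pushout
$$J=(C\wedge\mathbb S)\cup_{C\wedge C}(\mathbb S\wedge C).$$
The two squares and $\Delta$ give a square for $vv'$ over $W_{m+m'}$ whose right side is $J\to\mathbb S$. Since $J$ is $\ell$-connective, this map factors uniquely through $C$. We thus obtain a lifting of $vv'$. The induced map of cofibres $\mathbb S_\ell\wedge\mathbb S_\ell\to\mathbb S_\ell$ preserves the unit, so it is the multiplication. Hence
$$D(vv')=D(v)D(v').$$

The spectrum $C\wedge C$ is $2\ell$-connective, and $K$ has no homotopy in degrees $\ge2\ell$, because $\ell'\le\ell$. So $J\to C\to K$ factors uniquely through
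$$J/(C\wedge C)=(C\wedge\mathbb S_\ell)\vee(\mathbb S_\ell\wedge C).$$
On each summand the resulting map extends $C\to K$. By the same connectivity argument it is given by the $\Lambda$-action on $K$. Pulling back along $\Delta$ and using cocommutativity gives
$$E(vv')=D(v')E(v)+D(v)E(v').$$

Choose a lifting of $z^M$ by Lemma 4.4, and put $D=D(z^M)$ and $E=E(z^M)$. By induction, the product liftings satisfy $D(z^{nM})=D^n$ and $E(z^{nM})=nD^{n-1}E$. ∎

## 5. Comparison with the Radon–Hurwitz construction

Let $\Omega$ be the commutative ring $\bigoplus_V\Lambda^V(B)$, where $V$ runs over the even degrees of virtual rank 0. Restriction to a point assigns to each homogeneous element a *fibre degree* in $\pi_0\Lambda=\mathbb Z_{(2)}$. Let $\mathfrak m\subset\Omega$ be the ideal spanned by the homogeneous elements of even fibre degree. It contains 2.

**Lemma 5.1.** *We can write $D=\sum_{a=0}^q\lambda_aX^aY^{q-a}$ with homogeneous $\lambda_a\in\Omega$. The elements $\lambda_0$ and $\lambda_q$ have odd fibre degree, and $\lambda_a\in\mathfrak m$ for $0<a<q$.*

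*Proof.* The operation $(\lambda_a)\mapsto\sum\lambda_aX^aY^{q-a}$ is induced by a map of spectra
$$B^{-M\gamma}/W_q^{-M\gamma}\longrightarrow\bigvee_{a=0}^qB^{\,ap\xi_1+(q-a)p\xi_2-M\gamma}.$$
In mod 2 cohomology this is the surjection $H^{\oplus(q+1)}\to I^q$ of (2), shifted by $-M$. Its kernel starts in degree $p$. So the cofibre of the map is $p$-connective. Since $\ell'<p$, every map from this cofibre to $\Sigma\Lambda$ is null. Hence $D$ has the stated form.

The mod 2 image of $D$ in $I^q\subset H$ is $(x+y)^M=x^M+y^M$. This determines the parities of the fibre degrees. ∎

**Lemma 5.2.** *We have $\mathfrak m^{2i+1}y=0$ in the $\Lambda$-cohomology of $B$.*

*Proof.* Let $\theta\in\Lambda^V(B)$ be a product of $2i+1$ homogeneous elements of $\mathfrak m$. Over $B^{(\ell')}$ each factor lifts to $\mathbb S$, and each lift is zero in mod 2 cohomology. So $\theta|B^{(\ell')}$ lifts to a class of Adams filtration at least $2i+1$.

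Multiplication by $y$ is induced by a map $B^{-V-\xi_2}\to B^{-V}$. Let $Z$ be the $\ell'$-skeleton of the source. On $Z$ this map factors through $(B^{(\ell')})^{-V}$. Hence $\theta y|Z$ lifts to a map $Z\to\mathbb S$ of filtration at least $2i+1$.

As an $Sq^1$-complex, $H^*(B^{-V-\xi_2})$ is $y^{-1}\mathbb F_2[x,y]$, which is acyclic. So $H^*Z$ has no $Sq^1$-homology below degree $\ell'$. Since $\ell'<\rho_{2i}$, Lemma 2.2 gives $\theta y|Z=0$. Restriction to $Z$ is injective on maps to $\Lambda$, so $\theta y=0$. ∎

**Lemma 5.3.** *For $k\ge1$, write $\big(\sum_a\lambda_at^a\big)^{kr-1}=\sum_a\kappa_at^a$ in $\Omega[t]$. Then, modulo $\mathfrak m^{i+1}$,*
$$\kappa_{(r-1)q}\equiv\binom{kr-1}{r-1}\lambda_0^{(k-1)r}\lambda_q^{r-1},\qquad \kappa_a\equiv0\quad\text{for }(r-1)q<a<rq .$$

*Proof.* Put $\epsilon=\sum_{0<a<q}\lambda_at^a$. The power equals
$$\sum_{v+w\le kr-1}\binom{kr-1}{v+w}\binom{v+w}{w}\lambda_0^{kr-1-v-w}\lambda_q^v\,t^{qv}\epsilon^w .$$
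In degrees $(r-1)q\le a<rq$, the terms with $w=0$ give exactly the stated expressions.

A term with $w\ge1$ involves only degrees strictly between $qv$ and $q(v+w)$. It contributes to our range only if $v<r\le v+w$. In that case $r=2^i$ is a factor in the numerator of $\binom{v+w}{w}=(v+1)\cdots(v+w)/w!$. So
$$\nu\binom{v+w}{w}\ge i-\nu(w!)\ge i-w+1.$$
Since $2\in\mathfrak m$ and $\epsilon^w$ has coefficients in $\mathfrak m^w$, the term has coefficients in $\mathfrak m^{i+1}$. ∎

**Lemma 5.4.**

1. *The class $y^{p-c}z^N$ vanishes on $Q_{rq,1}=P^{N-1}\times P^{p-1}$.*
2. *There is a class $U\in R^{N(\gamma-\xi_2)}(B)$ whose image in $\Omega$ is congruent to $\lambda_0^r$ modulo $\mathfrak m^{i+1}$.*

*Proof.* We use two facts about the Clifford algebra on $n$ anticommuting generators of square $-1$ [ABS]. It has an orthogonal module of dimension $2^s$ if $n+1\le\rho_s$. If $n\not\equiv3\pmod4$, its orthogonal modules are determined up to isometry by their dimension.

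(1) As $c\le\rho_e$, there is such a module structure on $\mathbb R^N$ with generators $e_1,\dots,e_{c-1}$. For $w\in\mathbb R^c$ and $a\in\mathbb R^N$, put $w\cdot a=w_0a+\sum_{t\ge1} w_te_ta$. Then $|w\cdot a|=|w||a|$. On $S^{N-1}\times S(\mathbb R^c\oplus\mathbb R^{p-c})$, the formula
$$(a,(w,w'))\mapsto(w\cdot a,\ w')$$
defines a nowhere zero section of $N\gamma\oplus(p-c)\xi_2$.

(2) The same multiplication trivializes $N\xi$ over $P^{c-1}$. This gives an invertible class in $\mathbb S^{N\xi-N}(P^{c-1})$. Since $R=\mathbb S_{c-1}$, its image extends uniquely to an invertible class $U_0\in R^{N\xi-N}(P^\infty)$.

Choose $n\in\{\ell',\ell'+1\}$ with $n\not\equiv3\pmod 4$. By (1), we have $n\le c-1$ and $n+1\le\rho_j+1\le\rho_{L+j}$. As a module over the first $n$ generators, $\mathbb R^N$ is therefore the orthogonal sum of $r$ copies of a module $\mathbb R^M$. We take coordinates on $\mathbb R^N$ adapted to this decomposition from the start.

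Over $P^n$, our trivialization of $N\xi$ is then the $r$-fold sum of a trivialization of $M\xi$. Since $n\ge\ell'$, the image of $U_0$ in $\Lambda$-cohomology is $u_0^r$ for an invertible class $u_0\in\Lambda^{M\xi-M}(P^\infty)$. Pull back along the maps classifying $\gamma$ and $\xi_2$, and put
$$U=U_0(\gamma)\,U_0(\xi_2)^{-1},\qquad u=u_0(\gamma)\,u_0(\xi_2)^{-1}.$$
Then $U$ maps to $u^r$.

Both $u$ and $\lambda_0$ lie in $\Lambda^{M(\gamma-\xi_2)}(B)$ and have odd fibre degree. So $u\equiv\lambda_0\pmod{\mathfrak m}$. Because $2\in\mathfrak m$, squaring turns a congruence modulo $\mathfrak m^s$, with $s\ge1$, into one modulo $\mathfrak m^{s+1}$. Hence $u^r\equiv\lambda_0^r\pmod{\mathfrak m^{i+1}}$. ∎

**Proof of Theorem 4.1.** Define
$$\Theta=\iota\big(r\,y^{p-c}\lambda_q^{r-1}X^{(r-1)q}E\big)\in R^{N\gamma+(p-c)\xi_2}(W_{rq}).$$
This class does not depend on $k$. For $k\ge1$, put $m=(k-1)rq$ and
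$$Q=Q_{rq,\,m+1}=P^{N-1}\times P^{(k-1)N+p-1}\subset W_{krq}.$$
Proposition 4.5 with $n=kr$, together with Lemma 5.1, gives
$$y^{p-c}z^{kN}|W_{krq}=\iota\Big(kr\,y^{p-c}\sum_a\kappa_aX^aY^{(kr-1)q-a}E\Big).$$

Restrict this equation to $Q$. By Lemma 4.3, the term with index $a$ vanishes if $Q_{rq-a,\ a-(r-1)q+1}$ is empty. So only the indices $(r-1)q\le a<rq$ remain.

We have $r\in\mathfrak m^i$ and $p-c\ge1$. By Lemma 5.2, $r\,y^{p-c}$ annihilates $\mathfrak m^{i+1}$. We may therefore substitute the congruences of Lemmas 5.3 and 5.4(2). Since $\iota$ is $R$-linear, we obtain, in $R$-cohomology,
$$y^{p-c}z^{kN}|Q=k\binom{kr-1}{r-1}\,U^{k-1}\,(Y^m\Theta)|Q. \tag{3}$$

For $k=1$, equation (3) and Lemma 5.4(1) show that $\Theta$ vanishes on $Q_{rq,1}$. By Lemma 4.3, $Y^m\Theta$ then vanishes on $Q_{rq,m+1}$ for every $m\ge0$. So the left side of (3) is zero for every $k$.

The Thom spectrum $Q^{-kN\gamma-(p-c)\xi_2}$ has dimension $c-2$, and $R=\mathbb S_{c-1}$. Hence $y^{p-c}z^{kN}|Q=0$ in $\mathbb S$-cohomology.

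Apply Lemma 2.1 to $\eta=kN\xi\oplus\mathbb R^{p-c}$ with $b=(k-1)N+p$. Here $\operatorname{rank}\eta-b=N-c$. The condition $N-1<2(N-c)$ holds because $c<p\le N/4$. So $kN\xi$ is stably equivalent to a bundle of rank $N-c$.

The stable normal bundle of $P^{N-1}$ is $-N\xi$. Since $\xi-1$ has finite order in $\widetilde{KO}(P^{N-1})$, this is the stable class of $kN\xi$ for some $k\ge1$. Hirsch's theorem [H] gives an immersion of codimension $N-c$. ∎

## 6. Proof of Theorem A

For $13\le e\le23$, apply Theorem 4.1 with the following parameters. In each column, $c$ is the minimum appearing in that theorem.

| $e$ | 13 | 14 | 15 | 16 | 17 | 18 | 19 | 20 | 21 | 22 | 23 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $L$ | 5 | 5 | 5 | 5 | 5 | 6 | 6 | 6 | 6 | 6 | 6 |
| $j$ | 6 | 7 | 7 | 7 | 8 | 8 | 9 | 10 | 11 | 11 | 11 |
| $i$ | 2 | 2 | 3 | 4 | 4 | 4 | 4 | 4 | 4 | 5 | 6 |
| $c$ | 20 | 24 | 27 | 31 | 31 | 33 | 34 | 36 | 40 | 43 | 47 |

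For $24\le e\le31$, the following parameters allow $c=\rho_e$.

| $e$ | 24 | 25 | 26 | 27 | 28 | 29 | 30 | 31 |
|---|---|---|---|---|---|---|---|---|
| $L$ | 6 | 6 | 6 | 6 | 6 | 6 | 6 | 7 |
| $j$ | 12 | 13 | 14 | 15 | 15 | 15 | 16 | 16 |
| $i$ | 6 | 6 | 6 | 6 | 7 | 8 | 8 | 8 |
| $\rho_e$ | 49 | 50 | 52 | 56 | 57 | 58 | 60 | 64 |
| $2\rho_j-1$ | 49 | 51 | 55 | 63 | 63 | 63 | 65 | 65 |
| $\rho_j+\rho_{2i}-1$ | 49 | 50 | 52 | 56 | 59 | 64 | 65 | 65 |

Replacing $(L,j,i)$ by $(L+2,j+4,i+2)$ increases $e$ by 8. It increases each of $\rho_e$, $2\rho_j-1$ and $\rho_j+\rho_{2i}-1$ by exactly 16, and it increases $2^L-1$ by more than 16. So Theorem 4.1 applies with $c=\rho_e$ for every $e\ge24$.

Thus $P^{2^e-1}$ immerses in $\mathbb R^{2^{e+1}-\rho_e-1}$ for all $e\ge24$. By James's theorem [J], it does not immerse in any smaller dimension. ∎
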